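\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumitem}
\usepackage[OT2,T1]{fontenc}
\usepackage{hyperref}
\DeclareSymbolFont{cyrletters}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyrletters}{"58}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Cor}{Cor}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\HH}{H}

\title[Multinorm equations with a polynomial right-hand side]{On the Hasse principle for multinorm equations with a polynomial right-hand side}
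\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study equations that express a polynomial as a product of norms over a number field, assuming that the degenerate fibres are pseudo-split. The failure of the multinorm principle in the fibres is then the only difficulty, and we give a method to overcome it which does not use Schinzel's hypothesis. We prove that the Brauer--Manin obstruction controls the Hasse principle and weak approximation for decomposable forms in general position with fewer than twice as many factors as variables, and for a cubic multiplied by arbitrarily many distinct linear factors. For any polynomial with $r$ irrational roots, we obtain closed points of every degree $d\geq r/2$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $K$ be a number field, let $L=(L_1,\dots,L_n)$ be a tuple of finite extensions of $K$ and let $P\in K[t_1,\dots,t_m]$ be non-zero. This paper concerns the $K$-variety
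\begin{equation}\label{eq:X}
X:\ \prod_{i=1}^n N_{L_i/K}(\Xi_i)=P(t)\neq 0.
\end{equation}
Let $X^c$ be a smooth projective model of $X$. A conjecture of Colliot-Th\'el\`ene predicts that $X^c(K)$ is dense in the Brauer--Manin set $X^c(\A_K)^{\Br}$. When this happens, we say that $X$ \emph{satisfies} (BM).

The fibres of $X$ over the $t$-space are principal homogeneous spaces under the multinorm one torus $T$ of $L$. To find a rational point on $X$ one has to solve two problems. First, the fibre at $t$ must have points everywhere locally. Second, the class of $P(t)$ in the obstruction group $\Sha(T)$ must vanish. Macedo \cite{Mac} described this group for an arbitrary tuple $L$. Our subject is the way in which the class of $P(t)$ varies with $t$.

We work under a hypothesis that removes the first problem and leaves the second intact. All our polynomials split into linear factors over $\overline K$, so they have the shape
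\begin{equation}\label{eq:P}
P(t)=c\prod_{j} N_{E_j/K}(\ell_j(t))^{e_j},
\end{equation}
where $c\in K^*$, the $E_j/K$ are finite extensions and $\ell_j\in E_j[t_1,\dots,t_m]$ has degree at most $1$. We call the pair $(L,P)$ \emph{pseudo-split} if, for every $j$ and almost every place $w$ of $E_j$, the exponent $e_j$ is divisible by the greatest common divisor of the degrees of the field factors of $\prod_i L_i\otimes_K E_{j,w}$. If $G$ denotes the Galois group of a Galois extension of $K$ containing the $L_i$, this holds in two basic cases:
\begin{itemize}
\item $P$ is arbitrary and every element of $G$ fixes an embedding of some $L_i$, that is, $\prod_i L_i$ is pseudo-split in the sense of Loughran, Skorobogatov and Smeets \cite{LSS};
\item $L$ is arbitrary and every $e_j$ is a multiple of the exponent of $G$.
\end{itemize}
The model example, which goes back to Colliot-Th\'el\`ene \cite{CT}, is
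\begin{equation}\label{eq:triple}
(x_1^2-ay_1^2)(x_2^2-by_2^2)(x_3^2-aby_3^2)=P(t).
\end{equation}
Every smooth fibre of \eqref{eq:triple} is everywhere locally soluble, yet (BM) is open for general $P$. For $m=1$, the closest earlier results are the following.
\begin{enumerate}
\item Wei \cite{Wei} proved (BM) for \eqref{eq:triple} under Schinzel's hypothesis.
\item When $K=\Q$ and all the roots of $P$ are rational, (BM) was proved for \eqref{eq:triple} by Harpaz, Skorobogatov and Wittenberg \cite{HSW}. For general $L$ it follows from work of Browning and Matthiesen \cite{BM} and of Harpaz and Wittenberg \cite{HW}.
\item Achenjang and Woo \cite{AW} allow one imaginary quadratic factor alongside the linear ones, for conic bundles and related fibrations over $\Q$.
\item Harpaz, Wei and Wittenberg \cite{HWW} treat fibrations whose non-split fibres lie over a scheme of degree at most $2$, and several cases of degree $3$. Shute \cite{Shu} treats norm equations with factors of degree at most $3$ when the set of primes to be sifted has small density.
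\end{enumerate}

In this paper we give a criterion (Theorem \ref{thm:criterion}) which forces the obstruction to vanish in some fibre. It asks for a large finite family of fibres whose values $P(t)$ are built from comparatively few common factors, together with one freely adjustable factor each. Nothing has to be known about the common factors. Polynomial identities then do the work usually assigned to a sieve. We apply the criterion in three situations, over an arbitrary number field and for pseudo-split $(L,P)$.

First, let $P$ be a form in $m$ variables whose zero locus consists of hyperplanes in general position. We show (Theorem \ref{thm:forms}) that $X$ satisfies (BM) if there are at most $2m-1$ hyperplanes, or if at most $2m-2$ of them are not defined over $K$. This covers the incomplete norm forms
\[
P=N_{K(\theta)/K}(t_1+t_2\theta+\dots+t_m\theta^{m-1})\qquad\text{for all } m>\tfrac12[K(\theta):K].
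\]
For comparison, Maynard's theorem \cite{May} on prime values of such forms over $\Q$ needs the proportion $3/4$ in place of $1/2$, or $15/22$ for pure fields.

Second, let $P$ be any polynomial in one variable with $r$ distinct roots outside $K$. If there is no Brauer--Manin obstruction, we obtain (Theorem \ref{thm:closed}) closed points on $X$ of every degree $d\geq r/2$, with prescribed local behaviour. The bound has the same shape as that of Colliot-Th\'el\`ene and Coray \cite{CTC} for conic bundles, but the rational roots are not counted.

Third, we show (Theorem \ref{thm:cubic}) that $X$ satisfies (BM) when $P=cQ(t)^e$ and $Q$ has a simple root in $K$ and at most three distinct roots outside $K$. In particular, \eqref{eq:triple} satisfies weak approximation when $P$ is an irreducible cubic times any positive number of distinct linear factors.

These results fall short of the full conjecture in two respects. We prove nothing when $(L,P)$ is not pseudo-split, and for $m=1$ we do not reach rational points when $P$ has four or more irrational roots.

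The main analytic input is the Gowers uniformity of aperiodic multiplicative functions, due to Frantzikinakis and Host \cite{FH} over $\Q$ and to Sun \cite{Sun} in general. The factorizations in Section \ref{sec:applications} are of the kind that underlie the bilinear sums of Heath-Brown \cite{HB} and Maynard \cite{May}. Polynomial identities were used to produce sign changes of multiplicative functions by Ter\"av\"ainen \cite{Ter}, among others. The counting step in our criterion is a finite form of Furstenberg's principle that independent processes are disjoint from processes of zero entropy \cite{Fur}.

\subsection*{Notation}
We also write $L$ for the algebra $\prod_iL_i$ and $N_L$ for its norm to $K$. For a finite \'etale $K$-algebra $F$, a place $v$ of $K$ and a finite set $S$ of places of $K$, we use the notation:

\medskip
\begin{tabular}{ll}
$F_v$, $F_S$ & the algebras $F\otimes_KK_v$ and $\prod_{v\in S}F_v$\\
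$C_F$ & the id\`ele class group of $F$\\
$\mu_v$ & the restriction to $F_v^*$ of a homomorphism $\mu$ defined on $C_F$\\
$w\nmid S$ & $w$ is a place of $F$ that lies over no place of $S$
\end{tabular}
\medskip

\noindent A \emph{character of $F$} is a continuous homomorphism $C_F\to\Q/\Z$ of finite order. Finite places are identified with normalized valuations, and $\mathrm e(x)=\exp(2\pi ix)$.

\section{The obstruction in a family of multinorm equations}\label{sec:obstruction}

In this section we express the obstruction in the fibre at $t$ in terms of the prime factorizations of the $\ell_j(t)$. We fix a finite Galois extension $N/K$ containing the $L_i$, with group $G$. We first recall the case of a single fibre.

\begin{proposition}\label{prop:sansuc}
There are a finite abelian group $A$ and a continuous homomorphism $\chi\colon C_L\to A$ with the following properties.
\begin{enumerate}[label=(\roman*)]
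\item For almost all $v$, the map $\chi_v$ vanishes on $T(K_v)$.
\item Let $K'/K$ be a finite extension linearly disjoint from $N$ and let $c'\in K'^*$. For each place $w$ of $K'$, lying over $v$, let $\Xi_w\in L\otimes_KK'_w$ have norm $c'$. If
\[
\sum_w\chi_v(N_{K'_w/K_v}\Xi_w)=0,
\]
then $(\Xi_w)$ is a limit, in the product topology, of elements of $L\otimes_KK'$ of norm $c'$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Sansuc \cite[\S8]{San}, the $K'$-variety $N_L(\Xi)=c'$ satisfies (BM). Its unramified Brauer group modulo constants is identified with the group $\Sha^2_\omega(K',\widehat T)$ of classes in $\HH^2(K',\widehat T)$ that vanish at almost all places \cite[\S9]{San}. This group consists of the classes in $\HH^2(G,\widehat T)$ that vanish on all cyclic subgroups. Hence it is finite, and restriction identifies it with $\Sha^2_\omega(K,\widehat T)$.

The module $\widehat T$ is the quotient by $\Z$ of the permutation module attached to $L$. Since $\HH^3(K,\Z)=0$, every class in $\HH^2(K,\widehat T)$ comes from $\HH^2(L,\Z)$, that is, from a character $\mu$ of $L$. Up to sign, the corresponding Brauer class is $\Cor_{L/K}(\mu,\Xi)$, whose invariant at $\Xi_w$ is $\mu_v(N_{K'_w/K_v}\Xi_w)$. If the image of $\mu$ vanishes in $\HH^2(K_v,\widehat T)$, this Brauer class is constant on $T$ over $K_v$, so $\mu_v$ vanishes on $T(K_v)$. We let $\chi$ be a tuple of characters lifting a finite set of generators of $\Sha^2_\omega(K,\widehat T)$.
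\end{proof}

Now fix an expression \eqref{eq:P} for which $(L,P)$ is pseudo-split. We allow negative exponents $e_j$ and constant $\ell_j\ne 0$, and we require all the $\ell_j$ to be invertible on $X$. Let $N'/K$ be a finite Galois extension containing $N$, the $E_j$ and the abelian extensions of the $L_i$ cut out by $\chi$. Let $S_0$ be a finite set of places, containing the archimedean ones, outside which $N'/K$ is unramified, $c$ is a unit and Proposition \ref{prop:sansuc}(i) holds.

Let $v\notin S_0$. Every unit of $K_v$ is the norm of a unit of $L_v$, and $\chi_v$ vanishes on units and on $T(K_v)$. There is therefore a homomorphism $\phi_v\colon v(N_L(L_v^*))\to A$ such that
\[
\chi_v(\Xi)=\phi_v\big(v(N_L\Xi)\big)\qquad(\Xi\in L_v^*).
\]
Let $w$ be a place of $E_j$ above $v$. By the Chebotarev density theorem, the divisibility required of a pseudo-split pair holds at $w$. So some $\Xi\in L\otimes_KE_{j,w}$ has a norm of valuation $e_j$, and we may set
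\[
\varphi_j(w):=\chi_v(N_{E_{j,w}/K_v}\Xi)=\phi_v\big(e_j[E_{j,w}:K_v]\big).
\]
The second expression shows that $\varphi_j(w)$ is independent of $\Xi$. The first shows that it depends only on the Frobenius class of $w$ in $\Gal(N'/E_j)$. If $t\in K_v^m$ and the $\ell_j(t)$ are invertible, then $P(t)$ is a norm from $L_v$, and
\begin{equation}\label{eq:local}
\chi_v(\Xi)=\sum_j\sum_{w\mid v}w(\ell_j(t))\,\varphi_j(w)\qquad\text{for all }(t,\Xi)\in X(K_v).
\end{equation}

For a finite set of places $S\supset S_0$, define
\[
\Phi_j\colon E_j^*\to A,\quad \Phi_j(x)=\sum_{w\nmid S}w(x)\varphi_j(w),\qquad\text{and}\qquad \Phi_P(t)=\sum_j\Phi_j(\ell_j(t)).
\]

\begin{definition}
A homomorphism $\psi\colon A\to\Q/\Z$ is \emph{abelian at $j$} if there is a character $\omega_j$ of $E_j$, unramified outside $S_0$, that takes the value $\psi(\varphi_j(w))$ on a uniformizer at $w$ for every $w\nmid S_0$. These $\psi$ form a group. We let $A_j\subset A$ be its annihilator and we put $A_P=\sum_jA_j$.
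\end{definition}

Thus $\psi$ vanishes on $A_P$ if and only if it is abelian at every $j$. If $\psi$ is abelian at $j$, then
\begin{equation}\label{eq:recip}
\psi(\Phi_j(x))=-\sum_{v\in S}\omega_{j,v}(x)\qquad(x\in E_j^*).
\end{equation}
Call a non-empty open set $U\subset K_S^m$ \emph{small} if the $\ell_j$ are invertible on $U$ and each $\Phi_j(\ell_j(t))$ is constant modulo $A_j$ for $t\in K^m\cap U$. By \eqref{eq:recip}, any point at which the $\ell_j$ are invertible has a basis of small neighbourhoods.

For $\psi$ vanishing on $A_P$, consider
\[
\mathcal B_\psi=\Cor_{L/K}(\psi\circ\chi,\Xi)-\sum_j\Cor_{E_j/K}(\omega_j,\ell_j(t))\in\Br X.
\]
Its invariant at $(t,\Xi)\in X(K_v)$ is $\psi(\chi_v(\Xi))-\sum_j\omega_{j,v}(\ell_j(t))$. We say that a family of points $(t_v,\Xi_v)\in X(K_v)$, $v\in S$, is \emph{unobstructed} if these invariants add up to zero for every such $\psi$. To any family we attach the function
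\[
o(t)=\sum_{v\in S}\chi_v(\Xi_v)+\Phi_P(t).
\]

\begin{proposition}\label{prop:reduction}
\begin{enumerate}[label=(\roman*)]
\item Every point of $X^c(\A_K)^{\Br}$ can be approximated at $S$ by unobstructed families.
\item For an unobstructed family, $o(t)\in A_P$ for all $t\in K^m$ close enough to $(t_v)_{v\in S}$.
\item If $(t_v)_{v\in S}$ is a limit of points $t\in K^m$ with $o(t)=0$, then $(t_v,\Xi_v)_{v\in S}$ is a limit of points of $X(K)$.
\end{enumerate}
\end{proposition}

\begin{proof}
By \eqref{eq:local}, the class $\mathcal B_\psi$ vanishes on $X(K_v)$ for all $v\notin S_0$. A ramified class takes a non-zero value at infinitely many places \cite[Th\'eor\`eme 2.1.1]{Har}, so $\mathcal B_\psi\in\Br X^c$. By continuity it vanishes on $X^c(K_v)$ for $v\notin S_0$. There are finitely many $\psi$, so (i) follows by moving the points at $S$ slightly into $X$.

If $\psi$ vanishes on $A_P$ and $t$ is close to $(t_v)$, then \eqref{eq:recip} gives
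\[
\psi(o(t))=\sum_{v\in S}\inv_v\mathcal B_\psi(t_v,\Xi_v)=0.
\]
This proves (ii).

For (iii), take $t$ close to $(t_v)$. For $v\in S$ the implicit function theorem gives $\Xi_v'$ of norm $P(t)$, close to $\Xi_v$, with $\chi_v(\Xi'_v)=\chi_v(\Xi_v)$. For $v\notin S$ choose any $\Xi'_v$ of norm $P(t)$. By \eqref{eq:local} we have $\sum_v\chi_v(\Xi'_v)=o(t)$, and Proposition \ref{prop:sansuc} applies with $K'=K$.
\end{proof}

\section{Varying the obstruction}\label{sec:varying}

We now show that, apart from \eqref{eq:recip}, the values of $\Phi_j$ at distinct translates of a variable satisfy no constraint. We then deduce our criterion. The set $S\supset S_0$ is fixed until Theorem \ref{thm:criterion}.

Let $F$ be a number field of degree $D$, and identify $\cO_F$ with $\Z^D$ through an integral basis. A bounded function $g$ on $\cO_F$ is \emph{aperiodic} if, for every box $R\subset\R^D$ and every coset $\mathfrak c$ of a non-zero ideal, the sum of $g$ over $\mathfrak c\cap BR$ is $o(B^D)$ as $B\to\infty$. We use the following theorem.

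\begin{theorem}[{Sun \cite[Theorem 1.12]{Sun}; see \cite[Theorem 2.5]{FH} for $F=\Q$}]\label{thm:sun}
Let $g\colon\cO_F\to\mathbb C$ be multiplicative and aperiodic, with $|g|\leq1$. Then, for every $s\geq2$, the Gowers norm $\|g\|_{U^s([1,B]^D)}$ tends to $0$ as $B\to\infty$.
\end{theorem}

Changing the signs of the basis vectors and using the triangle inequality, we get the same conclusion for $[-B,B]^D$.

\begin{lemma}\label{lem:aperiodic}
Let $F=E_j$ and suppose that $\psi$ is not abelian at $j$. Then $g(x)=\mathrm e(\psi(\Phi_j(x)))$, with $g(0)=0$, is aperiodic on $\cO_F$.
\end{lemma}

\begin{proof}
The formula for $\Phi_j$ extends $g$ to a completely multiplicative function on ideals. We claim that for every unitary Hecke character $\Omega$ of $F$,
\begin{equation}\label{eq:diverge}
\sum_{\mathfrak p}\frac{1-\operatorname{Re}g(\mathfrak p)\overline{\Omega(\mathfrak p)}}{N\mathfrak p}=\infty.
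\end{equation}
Suppose not, and put $k=|A|$. Since $g^k=1$, the series $\sum(1-\operatorname{Re}\Omega^k(\mathfrak p))/N\mathfrak p$ converges. So $L(s,\Omega^k)$ has a pole at $s=1$, which means that $\Omega^k=1$. Now $g(\mathfrak p)$ and $\Omega(\mathfrak p)$ are both given by class functions on the Galois group of one finite extension of $F$. By Chebotarev's theorem, convergence forces these class functions to coincide. Hence $\Omega$ factors through $\Gal(N'/F)$ and $\psi$ is abelian at $j$, a contradiction.

The claim applies to all twists of $\Omega$ by $N^{i\tau}$, $\tau\in\R$. Hal\'asz's theorem for ideals \cite[Theorem 6.1]{LR} says that a multiplicative function of modulus at most $1$ satisfying \eqref{eq:diverge} for all these twists has mean value zero. Thus
\begin{equation}\label{eq:halasz}
\sum_{N\mathfrak a\leq x}g(\mathfrak a)\overline{\Omega(\mathfrak a)}=o(x),
\end{equation}
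where $\mathfrak a$ may be restricted to ideals prime to any fixed modulus.

To pass to boxes, let $\Sigma$ consist of the archimedean places of $F$ and the primes dividing the modulus of $\mathfrak c$. Up to an error of $\varepsilon B^D$, the sum to be estimated is
\[
\sum_xg(\mathfrak a_x)h(x/B).
\]
Here $x$ runs over the non-zero $\Sigma$-integers, $\mathfrak a_x$ is the part of $(x)$ prime to $\Sigma$, the function $h$ is continuous with compact support in $F_\Sigma^*$, and $B$ acts on the archimedean coordinates only. Summing $h$ over the $\Sigma$-units gives a continuous function of compact support on $F_\Sigma^*/\cO_{F,\Sigma}^*$. This is an open subgroup of $C_F/\prod_{w\notin\Sigma}\cO_w^*$, which is the product of $\R_{>0}$ and a compact group. Our function is therefore a uniform limit of finite sums of Hecke characters multiplied by step functions of the norm, all with support in a fixed compact set. The lemma now follows from \eqref{eq:halasz}.
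\end{proof}

\begin{proposition}\label{prop:patterns}
Let $j_1,\dots,j_J$ be indices, possibly repeated, with the same field $F=E_{j_1}=\dots=E_{j_J}$. Let $c_1,\dots,c_J\in F$ be distinct and let $W\subset F_S$ be open and non-empty. Then the set of vectors
\[
\big(\Phi_{j_1}(z-c_1),\dots,\Phi_{j_J}(z-c_J)\big),\qquad z\in F\cap W,\quad z\neq c_1,\dots,c_J,
\]
contains a coset of $A_{j_1}\times\dots\times A_{j_J}$.
\end{proposition}

\begin{proof}
After an affine change of the variable $z$, we may assume that the $c_k$ are non-zero integers of $F$. By \eqref{eq:recip} we may shrink $W$ so that it avoids the $c_k$ and all the vectors lie in a single coset of $\prod_kA_{j_k}$. Choose $x_0,y_0\in\cO_F$ with $x_0/y_0\in W$. For a suitable ideal $\mathfrak m$ and small boxes $R_1,R_2$ around $x_0,y_0$, we have $x/y\in W$ for all pairs
\[
x\in(x_0+\mathfrak m)\cap BR_1,\qquad y\in(y_0+\mathfrak m)\cap BR_2 .
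\]
The number of such pairs is $\asymp B^{2D}$. We show that the vectors attached to $z=x/y$ equidistribute in the coset as $B\to\infty$.

Let $\psi_1,\dots,\psi_J\colon A\to\Q/\Z$ be homomorphisms, with $\psi_1$, say, not abelian at $j_1$. Put $g_k=\mathrm e(\psi_k\circ\Phi_{j_k})$. We must prove that
\[
\sum_{x,y}\ \prod_kg_k(x-c_ky)\,\overline{g_k(y)}=o(B^{2D}).
\]
Choose $C$ so that $x$, $y$ and all the $x-c_ky$ lie in $[-CB,CB]^D$, and choose a prime $p$ between $10CB$ and $20CB$. The sum equals
\[
\sum_{x,y\in\cO_F/p}f(x)f'(y)\prod_kf_k(x-c_ky),
\]
where $|f|,|f'|\leq1$ and $f_k$ is the truncation of $g_k$ to $[-CB,CB]^D$. For large $p$, the elements $c_1$ and $c_1-c_k$ ($k\neq 1$) are invertible modulo $p$. So for each of the $J+1$ forms other than $x-c_1y$, we can translate $(x,y)$ along its kernel and thereby shift $x-c_1y$ by an arbitrary amount. One application of the Cauchy--Schwarz inequality for each of these forms bounds the sum by $p^{2D}\|f_1\|_{U^{J+1}(\cO_F/p)}$. This is $o(B^{2D})$ by Lemma \ref{lem:aperiodic} and Theorem \ref{thm:sun}.
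\end{proof}

We can now prove the main result of this section.

\begin{theorem}\label{thm:criterion}
Let $(L,P)$ be pseudo-split. Suppose that for every finite $S\supset S_0$ and every small $U\subset K_S^m$ there are a finite set $I$, a number $\nu<|I|/|A|^2$, a set $Z$, maps $\tau_i\colon Z\to K^m\cap U$ for $i\in I$, and maps $\alpha,\beta\colon Z\to A^I$, such that
\[
\big(\Phi_P(\tau_i(z))\big)_{i\in I}=\alpha(z)+\beta(z),\qquad|\alpha(Z)|\geq|A_P|^{|I|},\qquad|\beta(Z)|\leq|A|^{\nu}.
\]
Then, for every unobstructed family, $(t_v)_{v\in S}$ is a limit of points $t\in K^m$ with $o(t)=0$. In particular, $X$ satisfies \emph{(BM)}.
\end{theorem}

\begin{proof}
By Proposition \ref{prop:reduction}(ii), the point $(t_v)$ has a basis of small neighbourhoods $U$ on which $o$ takes values in $A_P$. Suppose that $o$ has no zero in such a $U$. Then $a=|A_P|$ is at least $2$, and the vector $(o(\tau_i(z)))_{i\in I}$ takes at most $(a-1)^{|I|}$ values. This vector and $\beta(z)$ together determine $\alpha(z)$, so
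\[
a^{|I|}\leq(a-1)^{|I|}|A|^\nu .
\]
On the other hand $(a/(a-1))^a\geq2$, and hence
\[
\Big(\frac a{a-1}\Big)^{|I|}\geq2^{|I|/|A|}>2^{\nu|A|}\geq|A|^\nu .
\]
This contradiction proves the first assertion. The second follows from Proposition \ref{prop:reduction}(i) and (iii).
\end{proof}

\section{Applications}\label{sec:applications}

In this section we construct the families of fibres required by Theorem \ref{thm:criterion}. We keep the notation of Sections \ref{sec:obstruction} and \ref{sec:varying}, and we begin with two algebraic lemmas.

\subsection{Preliminary results}

Linear forms on a vector space of dimension $m$ are \emph{in general position} if any $m$ or fewer of them are linearly independent. In the next lemma, $\overline K^r$ is a ring under coordinatewise multiplication.

\begin{lemma}\label{lem:transversal}
Let $\ell\colon\overline K^m\to\overline K^r$ be a linear map with image $V$.
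\begin{enumerate}[label=(\roman*)]
\item If the coordinates of $\ell$ are in general position and $r\leq2m-1$, then $\ell(t)V+\ell(t')V=\overline K^r$ for all $(t,t')$ in a dense Zariski open set.
\item Let $V_1,V_2\subset\overline K^m$ be subspaces on each of which the coordinates of $\ell$ are in general position. If $\dim V_1+\dim V_2\geq r$, then $\ell(V_1)+u\,\ell(V_2)=\overline K^r$ for all $u$ in a dense Zariski open subset of $\overline K^r$.
\end{enumerate}
\end{lemma}

\begin{proof}
Both conditions are open, so it suffices to give one example of each. In (i), if $r\leq m$ we take $\ell(t)=1$. Otherwise $0<r-m\leq m-1$. We can then choose $\ell(t)$ vanishing exactly in the first $r-m$ coordinates and $\ell(t')$ vanishing exactly in the last $r-m$. The spaces $\ell(t)V$ and $\ell(t')V$ consist of all vectors supported on the last $m$ and on the first $m$ coordinates respectively, so together they span $\overline K^r$. In (ii), take for $u$ the indicator vector of the last $\min(r,\dim V_2)$ coordinates.
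\end{proof}

For $s,u\in K$ and $\mu\in K^*$, consider the M\"obius transformation
\[
g(w)=s+\frac{\mu}{w-u},\qquad g^{-1}(x)=u+\frac\mu{x-s}.
\]
For $\xi\in\overline K$ different from $s$, we have
\begin{equation}\label{eq:moebius}
g(w)-\xi=(s-\xi)\,\frac{w-g^{-1}(\xi)}{w-u}.
\end{equation}
If $q\in K[x]$ is monic and $q(s)\neq0$, we write $q^g\in K[w]$ for the monic polynomial obtained by applying $g^{-1}$ to the roots of $q$.

The next lemma produces many transformations that move given quadratic points to few positions and given rational points to distinct positions. Its proof is in the spirit of constructions of point sets with many unit distances, such as that of Swanepoel and Valtr \cite{SV}.

\begin{lemma}\label{lem:moebius}
Let $\mathcal Q\subset K[x]$ be a finite set of monic quadratic polynomials. Let $\mathcal R\subset K$ be a finite non-empty set containing none of their roots, and let $U'\subset K_S$ be open and non-empty. Then there is a finite non-empty set $\mathcal G$ of transformations as above such that:
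\begin{enumerate}[label=(\roman*)]
\item for $g\in\mathcal G$, the point $g(\infty)$ lies in $U'$, is not in $\mathcal R$ and is not a root of any $q\in\mathcal Q$;
\item there are at most $|\mathcal G|$ distinct polynomials $q^g$ with $q\in\mathcal Q$ and $g\in\mathcal G$;
\item the points $g^{-1}(\rho)$, for $(g,\rho)\in\mathcal G\times\mathcal R$, are pairwise distinct.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $\mathcal Q$ is non-empty. Write $q=(x-a_q)^2-d_q$, put $M=2|\mathcal Q|^2$ and work first over $K(s_1,\dots,s_M)$, where the $s_k$ are indeterminates. For a map $\omega$ from a subset of $\{1,\dots,M\}$ to $\mathcal Q$, set
\[
\mu_\omega=\prod_k\omega_k(s_k)^{-1},
\]
the product being over the domain of $\omega$. Let $\Delta$ be the finite set of elements $\mu_\omega(a_{\omega_k}-s_k)$, where $1\leq k\leq M$ and $\omega$ is defined everywhere. A large box $\mathcal U$ in the free abelian group $\Z\Delta$ satisfies $|\mathcal U+\Delta|\leq2|\mathcal U|$.

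Consider the triples $(k,\omega',u)$ in which $\omega'$ has domain $\{1,\dots,M\}\setminus\{k\}$ and $u\in\mathcal U$. There are $M|\mathcal Q|^{M-1}|\mathcal U|$ of them. To each we attach
\[
g(w)=s_k+\frac{\mu_{\omega'}}{w-u}.
\]
For $q\in\mathcal Q$, extend $\omega'$ to $\omega$ by setting $\omega_k=q$. Since
\[
\frac1{a_q\pm\sqrt{d_q}-s_k}=\frac{a_q-s_k\mp\sqrt{d_q}}{q(s_k)},
\]
we find
\[
q^g(w)=\big(w-u-\mu_\omega(a_q-s_k)\big)^2-d_q\mu_\omega^2 .
\]
This polynomial is determined by $q$, by $\omega$ and by an element of $\mathcal U+\Delta$. The number of polynomials $q^g$ is therefore at most $2|\mathcal Q|^{M+1}|\mathcal U|$, which equals the number of triples.

Next consider $g^{-1}(\rho)=u+\mu_{\omega'}/(\rho-s_k)$. Neither $\mu_{\omega'}$ nor any element of $\Z\Delta$ has a pole along a hyperplane $s_{k'}=\rho'$ with $\rho'\in\mathcal R$. So $g^{-1}(\rho)$ has a pole along exactly one of these hyperplanes, and this determines $k$ and $\rho$. The residue determines $\mu_{\omega'}$ and hence $\omega'$, and then $u$ is determined as well. Thus the rational functions $g^{-1}(\rho)$ attached to the quadruples $(k,\omega',u,\rho)$ are pairwise distinct.

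Finally, $(K\cap U')^M$ is Zariski dense. We can therefore specialize the $s_k$ to elements of $K\cap U'$ in such a way that no denominator vanishes and these finitely many functions keep distinct values. Distinct triples then give distinct transformations, and the number of polynomials $q^g$ does not increase.
\end{proof}

\subsection{Decomposable forms}

\begin{theorem}\label{thm:forms}
Let $P$ be a form in $m\geq2$ variables whose zero locus over $\overline K$ is a union of hyperplanes in general position, and suppose that $(L,P)$ is pseudo-split. Assume that either
\begin{enumerate}[label=(\alph*)]
\item there are at most $2m-1$ hyperplanes, or
\item at most $2m-2$ of the hyperplanes are not defined over $K$.
\end{enumerate}
Then the hypothesis of Theorem \ref{thm:criterion} holds, and $X$ satisfies \emph{(BM)}. The same is true if some of the exponents $e_j$ are negative.
\end{theorem}

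\begin{proof}
Write $P$ as in \eqref{eq:P}, with one linear form $\ell_j$ for each Galois orbit of hyperplanes and with $E_j$ its field of definition. In case (a) let $J_1$ be the set of all indices. In case (b) let it be the set of $j$ with $E_j\neq K$. Let $J_2$ be the complement of $J_1$. Put $E=\prod_{j\in J_1}E_j$ and $r=\dim_KE$. Let $\ell\colon K^m\to E$ have components $\ell_j$, and let $\Phi_E=\sum_{j\in J_1}\Phi_j$, a homomorphism on $E^*$. For $w\in E$ consider
\[
\lambda_w\colon K^{2m}\to E,\quad(t,t')\mapsto\ell(t')-w\,\ell(t),\qquad Y_w=\ker\lambda_w .
\]

Fix $S$ and a small set $U$. By Lemma \ref{lem:transversal}(i) there is a pair $(t_0,t_0')\in K_S^m\times U$ such that $\ell(t_0)$ is invertible and $\lambda_{w_0}$ is surjective over $K_S$, where $w_0=\ell(t_0')/\ell(t_0)$. Let $I=\{1,\dots,|A|^2+1\}$. Choose distinct $c_k\in K$, for $k\in I$, so close to $0$ at $S$ that $t'_0-c_kt_0\in U$. Write $\tau_k=t'-c_kt$. On $Y_w$ we have the factorization
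\begin{equation}\label{eq:factor}
\ell(\tau_k)=(w-c_k)\,\ell(t).
\end{equation}
The kernel of a surjective linear map varies continuously with the map, and $Y_w$ is dense in $Y_w\otimes_KK_S$. So $w_0$ has a neighbourhood $W$ in $E_S$ such that, for every $w\in E\cap W$, some point of $Y_w$ has $\tau_k\in U$ for all $k$.

\medskip
\textbf{Claim:} For $w$ in a dense Zariski open set, the linear forms $\ell_j(\tau_k)$ with $(j,k)\in J_2\times I$ are pairwise independent on $Y_w$.

\textbf{Proof:} We are in case (b). Take two such forms, with indices $(j,k)\neq(j',k')$. It suffices to show that $\lambda_w$ is surjective on their common kernel, which has codimension $2$ in $K^{2m}$. Put $l=k'$ if $k'\neq k$, and otherwise let $l$ be any index other than $k$. In the coordinates $(\tau_k,\tau_l)$ we have
\[
(c_l-c_k)\lambda_w=(w-c_k)\ell(\tau_l)-(w-c_l)\ell(\tau_k).
\]
The common kernel is a product $V_1\times V_2$ of subspaces of dimensions $(m-1,m-1)$ or $(m-2,m)$. All the hyperplanes of $P$ are in general position, so the coordinates of $\ell$ over $\overline K$ are in general position on $V_1$ and on $V_2$. Since $r\leq2m-2$, Lemma \ref{lem:transversal}(ii) applies with $u=(w-c_k)/(w-c_l)$, which is a birational function of $w$.

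\medskip
Shrink $W$ to a non-empty product $\prod_{j\in J_1}W_j$ of open sets whose rational points satisfy the claim. Let $Z$ be the set of triples $(w,t,t')$ with $w\in E\cap W$, $(t,t')\in Y_w$ and $\tau_k\in U$ for all $k$. Both factors in \eqref{eq:factor} are then invertible, and $\Phi_P(\tau_k)=\alpha_k+\beta_k$ with
\[
\alpha_k=\Phi_E(w-c_k)+\sum_{j\in J_2}\Phi_j(\ell_j(\tau_k)),\qquad\beta_k=\Phi_E(\ell(t)).
\]
As $\beta_k$ does not depend on $k$, we may take $\nu=1$.

It remains to count the values of $\alpha$. Apply Proposition \ref{prop:patterns} to each $W_j$. As $w$ varies, the vector $(\Phi_E(w-c_k))_k$ covers a coset of $(\sum_{j\in J_1}A_j)^I$. Now fix $w$. Choose a general affine line in $Y_w$, with parameter $z$, through a general point at which all the $\tau_k$ lie in $U$. By the claim, the forms $\ell_j(\tau_k)$ restrict to polynomials of degree $1$ in $z$ with distinct roots. By Proposition \ref{prop:patterns} with $F=K$, the vector $(\Phi_j(\ell_j(\tau_k)))_{j\in J_2,k\in I}$ covers a coset of $\prod_{j\in J_2}A_j^I$. Because $U$ is small, this coset does not depend on $w$. Hence $\alpha(Z)$ contains a coset of $A_P^I$.
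\end{proof}

\subsection{Closed points of small degree}

\begin{theorem}\label{thm:closed}
Let $P\in K[t]$ have $r$ distinct roots outside $K$, and suppose that $(L,P)$ is pseudo-split. Let $(x_v)\in X^c(\A_K)^{\Br}$, let $S$ be a finite set of places and let $d\geq\max(1,r/2)$ be an integer. Then $X$ has a closed point of degree $d$ whose residue field is totally split at every $v\in S$ and whose $d$ conjugates over $K_v$ are as close to $x_v$ as we wish.
\end{theorem}

\begin{proof}
Write $P$ as in \eqref{eq:P} with $\ell_j=t-\theta_j$, and add a factor with $E_0=K$, $\ell_0=1$ and $e_0=-\deg P$. The pair remains pseudo-split, because for $v\notin S_0$ the integer $\deg P=\sum_{j\neq 0}\sum_{w\mid v}e_j[E_{j,w}:K_v]$ lies in $v(N_L(L_v^*))$. We may assume that $S\supset S_0$. By Proposition \ref{prop:reduction}(i), we may also replace $(x_v)_{v\in S}$ by an unobstructed family.

For a polynomial $f$ of degree at most $d$, let $\ell'_0(f)$ be its coefficient of degree $d$ and put $\ell'_j(f)=(-1)^df(\theta_j)$ for $j\neq0$. When $f$ has degree $d$ and is prime to $P$,
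\[
P'(f):=c^d\prod_jN_{E_j/K}(\ell_j'(f))^{e_j}=\prod_{f(\tau)=0}P(\tau).
\]
The conjugates of the $\ell_j'$ are linear forms in the $d+1$ coefficients of $f$. They are in general position by interpolation, and $r\leq2(d+1)-2$ of them are irrational. So Theorem \ref{thm:forms}(b) applies to $(L,P')$. The data $\varphi_j$, $A_j$ and $\omega_j$ are the same for $P'$ as for $P$.

For $v\in S$ choose $d$ points $(t_{v,k},\Xi_{v,k})\in X(K_v)$ close to $x_v$, with distinct $t_{v,k}$. Put $f_v=\prod_k(t-t_{v,k})$ and $\Xi_v=\prod_k\Xi_{v,k}$. Then $N_L(\Xi_v)=P'(f_v)$ and $\ell'_j(f_v)=\prod_k\ell_j(t_{v,k})$. So the invariant of $\mathcal B_\psi$ at $(f_v,\Xi_v)$ is $d$ times its invariant at $x_v$. Choose also a place $v_0\notin S$ that splits completely in $N$, a monic irreducible $f_{v_0}\in K_{v_0}[t]$ of degree $d$ prime to $P$, and any $\Xi_{v_0}$ of norm $P'(f_{v_0})$. The invariants at $v_0$ vanish by \eqref{eq:local}. We have thus built an unobstructed family for $(L,P')$, indexed by $S\cup\{v_0\}$.

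By Theorem \ref{thm:criterion} there is $f\in K[t]$, close to these $f_v$, with $o(f)=0$. It is irreducible over $K_{v_0}$, and $N$ embeds in $K_{v_0}$. Hence a root $\tau$ of $f$ generates a field $K'$ of degree $d$ that is linearly disjoint from $N$. Each $v\in S$ splits completely in $K'$, and at the places above $v$ we choose elements $\Xi_w$ of norm $P(\tau)$ close to the $\Xi_{v,k}$.

At any other place $w$ of $K'$, the element $P(\tau)$ is again a norm. Indeed, $c$ is a unit and $L$ is unramified there. Moreover, every field factor $F$ of $E_j\otimes_KK'_w$ contains a completion of $E_j$, so every $e_j$-th power in $F^*$ is a norm from $L\otimes_KF$. We choose any $\Xi_w$ of norm $P(\tau)$.

For each $v$, the element $\prod_{w\mid v}N_{K'_w/K_v}\Xi_w$ has norm $P'(f)$. By \eqref{eq:local} and continuity, the sum in Proposition \ref{prop:sansuc}(ii) equals $o(f)=0$. That proposition provides the required point of $X(K')$.
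\end{proof}

\subsection{A cubic factor and arbitrarily many linear factors}

For $d=1$, Theorem \ref{thm:closed} allows two irrational roots. The factorization \eqref{eq:factor} leaves no room for a third, and we replace it by a quadratic identity.

\begin{theorem}\label{thm:cubic}
Let $P=cQ^e$ with $c\in K^*$ and $e\geq1$, where $Q\in K[t]$ has a simple root in $K$ and at most three distinct roots outside $K$. If $(L,P)$ is pseudo-split, then $X$ satisfies \emph{(BM)}. If moreover $e=1$, then $X$ has a rational point and satisfies weak approximation.
\end{theorem}

\begin{proof}
We first prove (BM). By Theorem \ref{thm:closed} we may assume that there are exactly three irrational roots, so that they are conjugate over $K$. A M\"obius transformation of $t$ sends the simple root to infinity. After a further translation and a change of $c$, we have
\[
Q=N_{E/K}(t+\eta)^{n_0}\prod_{i\geq 1}(t-\kappa_i)^{n_i},\qquad3n_0+\sum_{i\geq 1}n_i=-1 .
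\]
Here $\kappa_i\in K$, $n_i\in\Z$, and $E=K(\eta)$ is a cubic field with $\eta^3=a\eta+b$ for some $a\in K$ and $b\in K^*$.

We keep the simple root in \eqref{eq:P} as a factor with index $\infty$, field $K$, exponent $e$ and $\ell_\infty=1$. The divisibility condition at this factor implies it at all the others. Write $\Phi=\Phi_\infty$. Every $\varphi_j(w)$ equals $(e_j/e)[E_{j,w}:K_v]\varphi_\infty(v)$. It follows that a homomorphism $\psi$ which is abelian at $\infty$ is abelian at every $j$, with $\omega_j=(e_j/e)\,\omega_\infty\circ N_{E_j/K}$. Therefore
\[
\Phi_P(t)=\Phi(Q(t)),\qquad A_P=A_\infty .
\]
Fix $S$, a small set $U\subset K_S$ and an integer $J>5|A|^2$. We verify the hypothesis of Theorem \ref{thm:criterion} in three steps.

\medskip
\textbf{Step 1: an identity.} Put
\[
q=x^2+(a-yz)x+b(z-y),\qquad l=(y+z)x+z(a-y^2)-b .
\]
Expanding and using $\eta^3=a\eta+b$ gives
\begin{equation}\label{eq:identity}
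q+l\eta=(x+y\eta+\eta^2)\,(x-yz+a+z\eta-\eta^2).
\end{equation}
Since $Q$ has degree $-1$, we also have
\begin{equation}\label{eq:Qql}
Q(q/l)=l\cdot N_{E/K}(q+l\eta)^{n_0}\prod_i(q-\kappa_il)^{n_i}.
\end{equation}
Neither factor in \eqref{eq:identity} vanishes at a point of $K^3$, so $q$ and $l$ have no common zero in $K^3$. On the line $x=y=0$, the function $q/l=bz/(az-b)$ is a M\"obius transformation. Hence the set of points of $K_S^3$ at which $l$ is invertible and $q/l\in U$ is open and non-empty. We choose a point $(x_0,y_0,z_0)\in K^3$ in it such that $y_0+z_0\neq0$ and the numbers
\begin{equation}\label{eq:generic}
j(z_0^3-az_0+b)+k(b+ay_0-y_0^3),\qquad1\leq j,k\leq J,
\end{equation}
are pairwise distinct. These conditions exclude only a proper Zariski closed set.

\medskip
\textbf{Step 2: making the cubic factors repeat.} We use the familiar grid with many incidences between points and lines, due to Erd\H os and Elekes. Let $\mathcal F$ be the set of triples of integers $f=(h,j,k)$ with $1\leq h\leq J^2$ and $1\leq j,k\leq J$, so that $|\mathcal F|=J^4$. For $\varepsilon\in K$, let $q_f,l_f\in K[x]$ be obtained from $q,l$ by the substitution
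\[
(x,y,z)\longmapsto(x+\varepsilon jz_0+\varepsilon^2h,\ y_0+\varepsilon j,\ z_0+\varepsilon k).
\]
By \eqref{eq:identity} we have $q_f+l_f\eta=(x-\xi_f)(x-\xi_f')$ with $\xi_f,\xi_f'\in E\setminus K$. The element $\xi_f$ depends only on $(h,j)$. The substitution turns $x-yz$ into $x+\varepsilon^2(h-jk)-y_0(z_0+\varepsilon k)$, so $\xi'_f$ depends only on $(h-jk,k)$. There are thus at most $3J^3$ distinct elements among the $\xi_f$ and $\xi'_f$.

Let $\rho_f$ be the root of $l_f$, regarded as a rational function of $\varepsilon$. Its derivative at $\varepsilon=0$ is the number \eqref{eq:generic} divided by $-(y_0+z_0)^2$. So the function $\rho_f$ determines $(j,k)$. For fixed $(j,k)$ it equals $-\varepsilon^2h$ plus a term independent of $h$. The functions $\rho_f$ are therefore pairwise distinct.

Let $\mathcal Q$ be the set of monic quadratics $q_f-\kappa_il_f$. When $\varepsilon=0$, all the $f$ give the same pair $(q_f,l_f)$, and this pair has no common root. So no element of $\mathcal Q$ vanishes at any $\rho_{f'}$ when $\varepsilon=0$.

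We can now fix $\varepsilon\in K$, close to $0$ at $S$ and outside a finite set, with three properties:
\begin{itemize}
\item each $l_f$ has degree $1$, and the set $\mathcal R=\{\rho_f\}$ has $J^4$ elements;
\item no element of $\mathcal Q$ vanishes at a point of $\mathcal R$;
\item $q_f(x)/l_f(x)\in U$ for all $f\in\mathcal F$ and all $x$ in a neighbourhood $U'\subset K_S$ of $x_0$.
\end{itemize}

\medskip
\textbf{Step 3: making the quadratic factors repeat.} Apply Lemma \ref{lem:moebius} to $\mathcal Q$, $\mathcal R$ and $U'$. Put $I=\mathcal F\times\mathcal G$ and
\[
\tau_{f,g}(w)=\frac{q_f(g(w))}{l_f(g(w))}.
\]
Let $\mathcal V\subset K[w]$ consist of the polynomials
\[
w-g^{-1}(\infty),\qquad N_{E/K}(w-g^{-1}(\xi_f)),\qquad N_{E/K}(w-g^{-1}(\xi'_f)),\qquad p^g\quad(p\in\mathcal Q),
\]
for all $f$ and $g$. By Step 2 and Lemma \ref{lem:moebius}(ii),
\[
|\mathcal V|\leq|\mathcal G|+3J^3|\mathcal G|+|\mathcal G|\leq5J^3|\mathcal G|<|I|/|A|^2 .
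\]
By \eqref{eq:Qql} and \eqref{eq:moebius},
\[
Q(\tau_{f,g}(w))=\big(w-g^{-1}(\rho_f)\big)\,R_{f,g}(w),
\]
where $R_{f,g}$ is a non-zero constant times a product of integer powers of elements of $\mathcal V$.

Let $W\subset K_S$ be the set of $w$ that are sufficiently large at every $v\in S$, and put $Z=K\cap W$. For $w\in Z$, no element of $\mathcal V$ vanishes at $w$ and all the $g(w)$ lie in $U'$. Hence $\tau_{f,g}(w)\in U$. Define
\[
\alpha_{f,g}(w)=\Phi\big(w-g^{-1}(\rho_f)\big),\qquad\beta_{f,g}(w)=\Phi(R_{f,g}(w)).
\]
The vector $\beta(w)$ is determined by the elements $\Phi(\pi(w))$ with $\pi\in\mathcal V$, so it takes at most $|A|^{|\mathcal V|}$ values. The points $g^{-1}(\rho_f)$ are distinct by Lemma \ref{lem:moebius}(iii). By Proposition \ref{prop:patterns}, the vector $\alpha(w)$ takes at least $|A_\infty|^{|I|}=|A_P|^{|I|}$ values. Theorem \ref{thm:criterion}, with $\nu=|\mathcal V|$, now gives (BM).

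\medskip
Finally, suppose that $e=1$. Near its simple root, $P$ takes all small values in $K_v$, so $X(K_v)\neq\emptyset$ for every $v$. The arguments above, and the proof of Theorem \ref{thm:closed} with $d=1$, approximate every unobstructed family by rational points. It is thus enough to show that every family is unobstructed.

Let $\psi$ vanish on $A_P$, and let $\omega$ be the character of $K$ attached to $\psi$ at the simple root. The characters $\psi\circ\chi$ and $\omega\circ N_L$ agree at all $v\notin S_0$, so they are equal. Moreover $\omega_j=e_j\,\omega\circ N_{E_j/K}$ for all $j$. The invariant of $\mathcal B_\psi$ at any point of $X(K_v)$ is therefore
\[
\omega_v(P(t))-\omega_v(P(t)/c)=\omega_v(c).
\]
These invariants add up to zero over $S$, because $c$ is a unit and $\omega$ is unramified outside $S$.
\end{proof}

\begin{corollary}\label{cor:bicyclic}
Let $p$ be a prime and let $L_1,\dots,L_{p+1}$ be the subfields of degree $p$ of a Galois extension of $K$ with group $(\Z/p)^2$. Let $C\in K[t]$ be an irreducible cubic and let $\kappa_1,\dots,\kappa_s\in K$ be distinct, with $s\geq1$. Then the variety
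\[
\prod_{i=1}^{p+1}N_{L_i/K}(\Xi_i)=C(t)\,(t-\kappa_1)\cdots(t-\kappa_s)\neq0
\]
has a rational point and satisfies weak approximation.
\end{corollary}

\begin{proof}
The group $(\Z/p)^2$ is the union of its subgroups of order $p$, so the pair is pseudo-split and Theorem \ref{thm:cubic} applies.
\end{proof}

\begin{remark}
The conclusion of Corollary \ref{cor:bicyclic} cannot be obtained fibre by fibre. By \cite[\S4.4]{Mac}, the unramified Brauer group of each fibre is $(\Z/p)^{p-1}$ modulo constants, and either the multinorm principle for $L$ or weak approximation for $T$ fails. The case $p=2$ is equation \eqref{eq:triple}.
\end{remark}

\end{document}
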